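\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{\bf Unique continuation for fully nonlinear elliptic equations with non--smooth nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that unique continuation can fail for a uniformly elliptic equation $F(D^2u)=0$ in every dimension $n\geq3$, even when $u$ is $C^\infty$ and $F$ is $C^1$. We also find the critical regularity of $F$. If $DF$ has modulus of continuity $|\log r|^{-\beta}$, then strong unique continuation holds for viscosity solutions when $\beta>1/2$, and weak unique continuation may fail when $\beta<1/2$. In particular the $C^{1,1}$ hypothesis of Armstrong and Silvestre can be lowered to $C^{1,\alpha}$, but it cannot be removed.
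\vskip0.3cm\noindent{\bf Keywords}: unique continuation, fully nonlinear equations, viscosity solutions, Carleman estimates, Osgood condition
\end{abstract}

\section{Introduction}

This paper concerns the equation
\begin{equation}\label{eq}
F(D^2u)=0
\end{equation}
in a connected open set $\Omega\subseteq\R^n$, $n\geq2$. The real function $F$ is defined on the space $\mathbb S^n$ of symmetric matrices. We always assume that $F(0)=0$ and that, for some $0<\lambda_*\leq\lambda^*$,
$$
\lambda_*\tr N\leq F(M+N)-F(M)\leq\lambda^*\tr N
$$
for all $M,N\in\mathbb S^n$ with $N\geq0$. Solutions are continuous viscosity solutions.

We say that $F$ has the \emph{weak unique continuation property} if $u=0$ is the only solution which vanishes on a nonempty open subset of $\Omega$. It has the \emph{strong} property if $u=0$ is the only solution which vanishes to infinite order at some $x_0\in\Omega$, that is, $u(x)=O(|x-x_0|^m)$ for all $m$.

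Our question is whether uniform ellipticity alone gives these properties and, if it does not, how smooth $F$ has to be.

In the plane ellipticity is enough, because the gradient of a solution is a quasiregular map, up to a reflection (see \cite{BN}). In higher dimension Armstrong and Silvestre \cite{AS} proved the weak property when $F$ is $C^{1,1}$ near the origin, leaving open whether this hypothesis can be dropped. They combine the boundary Harnack inequality with Savin's theorem on flat solutions \cite{Sa}, and so reduce the problem to a linear equation with Lipschitz coefficients. The later extensions known to us, to operators depending on $x$ \cite{Ba} and to parabolic equations \cite{Par}, keep the $C^{1,1}$ hypothesis. The linear theory leaves little room for improvement along this route. It extends to coefficients with an Osgood modulus of continuity (Tarama \cite{Ta}; see Jeznach \cite{Je} for the strong property), but no further, by the examples of Pli\'s \cite{Pl}, Miller \cite{Mi} and Mandache \cite{Ma}. These examples do not decide the question for (\ref{eq}), since their coefficients are prescribed functions of $x$.

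In the first part of the paper we prove the strong property under a condition on the modulus of continuity $\mu$ of $DF$ at the origin. The condition is satisfied by all H\"older moduli, and even when $\mu(r)=o(|\log r|^{-1/2})$. The starting point is an idea which Del Santo and Prizzi \cite{DP}, following Tarama, used for backward parabolic operators. They take as Carleman weight a solution of $\Phi''=(\Phi')^2\mu(1/\Phi')$, and the Osgood condition says that this solution does not blow up. For (\ref{eq}) the error to be absorbed is governed by the size of the solution rather than by its frequency, and the appropriate equation has the form
$$
\Phi''=K(\Phi')^2\mu(\rho e^{-\theta\Phi})^2 .
$$
Such a weight can be used only if the solution is already known to decay at a comparable rate. A continuity argument in the Carleman parameter provides this information. For variational equations in divergence form, superlinear errors were treated with the frequency function by Ferreri, Spolaor and Velichkov \cite{FSV}.

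In the second part we construct a $C^1$ operator $F$, as close as we like to the Laplacian, which does not have the weak property. The same example shows that the exponent $1/2$ above is optimal. The solution is a chain of modes of increasing frequency, as in \cite{Pl} and \cite{DP}. As in the work of Nadirashvili and Vl\u adu\c t on nonclassical solutions \cite{NV}, $F$ is defined afterwards, starting from the set of Hessians of $u$. The difficulty is that an autonomous equation must recognize from $D^2u$ alone where the next mode is to be created, and the Hessian of a plane wave does not contain this information. We therefore bend each mode slightly, in such a way that the position can be read from the Hessian.

Section 2 contains the statements and some comments. The uniqueness results are proved in Section 3, and the example is constructed in Section 4.

Matrices carry the Euclidean norm, and $DF(M)$ is identified with an element of $\mathbb S^n$. The ball of radius $r$ centered at the origin is $B_r$.

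\section{Results and remarks}

By a modulus of continuity we mean a continuous, concave, strictly increasing function $\mu$ on $[0,1]$ which vanishes at $0$. We shall use the condition
\begin{equation}\label{O}
\liminf_{r\to0^+}\ \frac1{\log|\log r|}\int_r^1\frac{\mu(s)^2}{s}\,ds=0 .
\end{equation}

\begin{Rem}
Condition (\ref{O}) holds if $\int_0^1\mu(s)^2s^{-1}ds<\infty$, and also if $\mu(r)=o(|\log r|^{-1/2})$. It is a condition of Osgood type. Indeed, let $\omega_K(r)=r\exp(K\int_r^1\mu(s)^2s^{-1}ds)$. Then $\int_r^1ds/\omega_K(s)\geq r|\log r|/\omega_K(r)$, so (\ref{O}) implies $\int_0^1ds/\omega_K(s)=\infty$ for all $K>0$. If (\ref{O}) fails, then $\omega_K(r)\geq r|\log r|^2$ near $0$ for large $K$, and the integral converges.
\end{Rem}

The uniqueness theorem reads as follows.

\begin{Theorem}\label{t1}
Let $\mu$ satisfy (\ref{O}). Suppose that in a neighborhood of $0$ the function $F$ is $C^1$ and
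\begin{equation}\label{hyp}
|F(M)-\tr(DF(0)M)|\leq C_0|M|\,\mu(|M|).
\end{equation}
Let $u$ be a solution of (\ref{eq}) in $\Omega$ which vanishes to infinite order at a point, or vanishes on a set of positive measure.

Then $u=0$ in $\Omega$.
\end{Theorem}

Of course (\ref{hyp}) holds if $|DF(M)-DF(0)|\leq C_0\mu(|M|)$. No convexity is assumed, so $u$ is not known a priori to be $C^2$. Theorem \ref{t1} will be deduced from a result on differential inequalities.

\begin{Theorem}\label{t2}
Let $\mu$ satisfy (\ref{O}) and let $0<\alpha<1$. Suppose that, near the origin, $u$ is of class $C^{2,\alpha}$ and
\begin{equation}\label{ineq}
|\Delta u|\leq C_0|D^2u|\,\mu(|D^2u|).
\end{equation}
If $u$, $\nabla u$ and $D^2u$ vanish to infinite order at the origin, then $u=0$ in a neighborhood of the origin.
\end{Theorem}

The next theorem shows that a quantitative hypothesis such as (\ref{hyp}) is needed.

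\begin{Theorem}\label{t3}
Let $n\geq3$ and $0<\varepsilon<1$. There exist $F\in C^1(\mathbb S^n)\cap C^\infty(\mathbb S^n\setminus\{0\})$ and $u\in C^\infty(B_1)$ such that $F(0)=0$, $|DF-I|\leq\varepsilon$ on $\mathbb S^n$, and
$$
F(D^2u)=0\quad\text{in }B_1,\qquad \supp u=B_1\cap\{x_1\leq0\}.
$$
Moreover, there is $C>0$ such that, for all sufficiently small $r>0$,
\begin{equation}\label{mod}
\sup_{|M-N|\leq r}|DF(M)-DF(N)|\leq C\Big(\frac{\log|\log r|}{|\log r|}\Big)^{1/2}.
\end{equation}
\end{Theorem}

\begin{Rem}
For $n\geq3$, Theorems \ref{t1} and \ref{t3} locate the critical modulus of $DF$ at $|\log r|^{-1/2}$, up to a factor $(\log|\log r|)^{1/2}$. We do not know whether this factor can be removed from (\ref{mod}). For the inequality (\ref{ineq}) there is no such gap: Theorem \ref{t2} is false when $\mu(r)=|\log r|^{-1/2}$ near $0$ (see Remark \ref{last}).
\end{Rem}

\begin{Rem}
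Theorem \ref{t3} answers the question for the class of all uniformly elliptic operators. It does not decide it for narrower classes, such as convex or homogeneous operators. In particular our results say nothing about Pucci's equations.
\end{Rem}

\section{Proofs of Theorems 1 and 2}

For $x\neq0$ we write $t=-\log|x|$ and $d\nu=|x|^{-n-1}dx$. Functions of $t$ are regarded as radial functions of $x$. We need a Carleman estimate for the full Hessian. Estimates which exploit both the convexity of the weight and the gaps in the spectrum of the sphere are classical (see \cite{Ho}, \cite{KT}; the factorization below is also used in \cite{Li}). We include the proof of the version we use.

\begin{Prop}\label{p1}
Let $h\in C^1(\R)$ be convex and nondecreasing, with $h'$ locally Lipschitz. Let $\gamma:\R\to[0,1]$ be measurable and such that
\begin{equation}\label{adm}
\gamma^2(1+h')^2\leq h''+\dist(h',\Z+\tfrac12)^2\quad\text{a.e.}
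\end{equation}
Then, with a constant $C_n$ depending only on $n$,
\begin{equation}\label{carl}
\int\gamma^2e^{2h}|D^2u|^2\,d\nu\leq C_n\int e^{2h}|\Delta u|^2\,d\nu
\end{equation}
for all $u\in C^2_0(\R^n\setminus\{0\})$.
\end{Prop}

The proposition is proved in step a), Theorem \ref{t2} in steps b) and c), and Theorem \ref{t1} in steps d) and e).

\vskip0.2cm\noindent{\it a) the Carleman estimate}\vskip0.2cm

\noindent By density we may take $u$ smooth. Write $x=e^{-t}\omega$ and $u=e^{-5t/2}v(t,\omega)$, so that $d\nu=e^t\,dt\,d\omega$. Expand $v$ in an orthonormal basis of real spherical harmonics. If $V(t)$ is a coefficient of degree $k$, the corresponding coefficient of $e^{t/2}\Delta u$ is
$$
PV=(\partial_t-b)(\partial_t+a)V,\qquad a=k-\tfrac52,\quad b=k+n+\tfrac12 .
$$
Furthermore $e^{t/2}|D^2u|\leq C\sum_{i+j\leq2}|\partial_t^i\nabla_\omega^jv|$. By the spectral description of the Sobolev norms on the sphere, it is enough to show that
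\begin{equation}\label{mode}
\|\gamma e^hV''\|+b\|\gamma e^hV'\|+b^2\|\gamma e^hV\|\leq C\|e^hPV\|,
\end{equation}
where $\|\cdot\|$ is the norm of $L^2(\R)$ and $C$ depends only on $n$.

For $c\in\R$ and $g\in C_0^\infty(\R)$ an integration by parts gives
\begin{equation}\label{id}
\|e^h(g'+cg)\|^2=\|(e^hg)'\|^2+\int\big(h''+(h'-c)^2\big)e^{2h}g^2\,dt .
\end{equation}
Let $f=V'+aV$. Using (\ref{id}) with $c=-b$ and $g=f$, and recalling that $h',h''\geq0$, we get
\begin{equation}\label{ell}
\|e^hf'\|+b\|e^hf\|\leq C\|e^hPV\|.
\end{equation}
Since $a\in\Z+\frac12$ and $b=a+n+3$, condition (\ref{adm}) implies
$$
\gamma b\leq|h'-a|+\gamma(h'+n+3)\leq C\big(h''+(h'-a)^2\big)^{1/2}.
$$
Hence (\ref{id}) with $c=a$ gives $b\|\gamma e^hg\|\leq C\|e^h(g'+ag)\|$. We take $g=V'$ and $g=bV$, and use (\ref{ell}). This bounds the second and the third term in (\ref{mode}). The bound for the first follows from $V''=f'-aV'$ and $|a|\leq b$. Proposition \ref{p1} is proved.

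\vskip0.2cm\noindent{\it b) the weight function}\vskip0.2cm

\noindent Let $\theta=\alpha/(2\alpha+n)$ and $A=2C_0\sqrt{C_n}$. Fix $\rho\in(0,1)$ with $A\mu(\rho)\leq1/5$. For $s\in\R$ put $s_+=\max\{s,0\}$ and
$$
\gamma_0(s)=A\mu(\rho e^{-\theta s_+}),\qquad S(s)=25\int_0^s\gamma_0(\sigma)^2\,d\sigma .
$$
For $s>0$ we have $S(s)=25A^2\theta^{-1}\int_{\rho e^{-\theta s}}^\rho\mu(r)^2r^{-1}dr$. By (\ref{O}) there is a sequence $s_i\to\infty$ with $S(s_i)=o(\log s_i)$. In particular $\int_0^{s_i}e^{-S}\geq s_ie^{-S(s_i)}\to\infty$. Therefore $s\mapsto\int_0^se^{-S}$ is an increasing bijection of $\R$. Its inverse $\Phi\in C^2(\R)$ satisfies
\begin{equation}\label{ode}
\Phi(0)=0,\qquad\Phi'=e^{S(\Phi)},\qquad\Phi''=25\,\gamma_0(\Phi)^2(\Phi')^2 .
\end{equation}
As $\gamma_0$ is nonincreasing, $25\gamma_0(s_i)^2\leq S(s_i)/s_i$, and so $\gamma_0(s_i)e^{S(s_i)}\to0$.

Let $\Lambda\geq1$ be arbitrary, and let $s=s_i$ with $i$ so large that
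\begin{equation}\label{gap}
\gamma_0(s)\big(2+\Lambda e^{S(s)}\big)\leq\tfrac12 .
\end{equation}
For $0\leq\lambda\leq\Lambda$ we set
$$
p_\lambda(t)=\min\{\Phi(\lambda t)_+,\,s\}.
$$
For $0<\lambda\leq\Lambda$ let $t_\lambda=\Phi^{-1}(s)/\lambda$ and $q=\lambda e^{S(s)}$. We define $h\in C^1(\R)$ by
$$
h(t)=\Phi(\lambda t)\ \text{ for }t\leq t_\lambda,\qquad
h'(t)=\min\{q+t-t_\lambda,\lceil q\rceil\}\ \text{ for }t\geq t_\lambda,
$$
and we put $\gamma(t)=\gamma_0(p_\lambda(t))\leq1/5$. The function $h$ is convex and increasing, and it is affine for large $t$.

Let us check (\ref{adm}). If $t<t_\lambda$ and $h'\geq1/4$, then $\gamma^2(1+h')^2\leq25\gamma^2(h')^2=h''$ by (\ref{ode}). If $t<t_\lambda$ and $h'<1/4$, then $\gamma(1+h')\leq1/4\leq\dist(h',\Z+\frac12)$. If $t>t_\lambda$, the left side of (\ref{adm}) is at most $1/4$ by (\ref{gap}). The right side is then at least $1/4$, because either $h''=1$ or $h'$ is an integer.

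\vskip0.2cm\noindent{\it c) the continuity argument}\vskip0.2cm

\noindent Let $u$ be as in Theorem \ref{t2}. Inequality (\ref{ineq}) is preserved when $u$ is replaced by $r^{-2}u(rx)$. We may thus assume that it holds in $B_2$ and that $\|u\|_{C^{2,\alpha}(\overline B_2)}\leq\varepsilon$, where $\varepsilon\leq\rho/2$ will be chosen below. In this step the constants $C$ do not depend on $\varepsilon$, $\lambda$, $\Lambda$, $s$.

Define
$$
N(\lambda)=\sup_{0<|x|\leq2}e^{\theta p_\lambda(t)}|D^2u(x)|,\qquad0\leq\lambda\leq\Lambda .
$$
Since $0\leq p_\lambda\leq s$ and $D^2u(0)=0$, the function $N$ is continuous. Also $N(0)\leq\rho/2$. We claim that, for $0<\lambda\leq\Lambda$,
\begin{equation}\label{boot}
N(\lambda)\leq\rho\quad\Longrightarrow\quad N(\lambda)\leq\rho/2 .
\end{equation}

Suppose $N(\lambda)\leq\rho$. Then $\mu(|D^2u|)\leq\gamma/A$ in $B_2\setminus\{0\}$. If $\chi\in C_0^\infty(B_2)$ equals $1$ in $B_1$, it follows from (\ref{ineq}) that
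$$
|\Delta(\chi u)|\leq\frac{C_0}A\,\gamma\,|D^2(\chi u)|+C\varepsilon\,\mathbf 1_{B_2\setminus B_1}.
$$
Near the origin $e^h$ is a multiple of a power of $|x|$, while $u$, $\nabla u$, $D^2u$ vanish to infinite order. Cutting off near the origin and passing to the limit, we see that (\ref{carl}) holds for $\chi u$, with both sides finite. We have $2C_nC_0^2/A^2=1/2$, and $h\leq0$ outside $B_1$. Hence
$$
\int_{B_1}\gamma^2e^{2h}|D^2u|^2\,d\nu\leq C\varepsilon^2 .
$$
The concavity of $\mu$ gives $\gamma\geq\gamma_0(0)e^{-\theta p_\lambda}$. In $B_1$ we have $h\geq p_\lambda$, and $\theta\leq1/2$. Therefore
\begin{equation}\label{L2}
\int_{B_1}e^{p_\lambda}|D^2u|^2\,d\nu\leq C\varepsilon^2 .
\end{equation}

Let now $0<r=|x|\leq1$ and $m=|D^2u(x)|\leq1$. By the H\"older bound, $|D^2u|\geq m/2$ at the points of $B_r$ whose distance from $x$ is at most $r(m/2)^{1/\alpha}$. These points form a set which contains a ball of radius $\frac r2(m/2)^{1/\alpha}$. On $B_r$ the density of $\nu$ is at least $r^{-n}$, and $p_\lambda$ is not smaller than its value at $x$. So (\ref{L2}) gives $e^{p_\lambda(t)}m^{2+n/\alpha}\leq C\varepsilon^2$, that is,
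$$
e^{\theta p_\lambda(t)}|D^2u(x)|\leq(C\varepsilon^2)^\theta .
$$
We fix $\varepsilon$ so that the right side is at most $\rho/2$. For $1\leq|x|\leq2$ we have $p_\lambda=0$ and $|D^2u|\leq\rho/2$. This proves (\ref{boot}).

By continuity $N(\Lambda)\leq\rho$. Letting $i\to\infty$ we obtain
$$
|D^2u(x)|\leq\rho\,e^{-\theta\Phi(\Lambda t)}\qquad\text{for }0<|x|<1 .
$$
Since $\Lambda$ is arbitrary, $D^2u=0$ in $B_1$, and then $u=0$ in $B_1$. Theorem \ref{t2} is proved.

\vskip0.2cm\noindent{\it d) flat solutions}\vskip0.2cm

\noindent Let $F$ be as in Theorem \ref{t1}. The matrix $DF(0)$ is positive definite, so after a linear change of variables we may assume $DF(0)=I$. As $\mu$ is concave, (\ref{hyp}) remains valid with a different constant.

Let $\mathcal S$ be the class of continuous functions $w$ such that $\mathcal P^-(D^2w)\leq0\leq\mathcal P^+(D^2w)$ in the viscosity sense, where $\mathcal P^\pm$ are the Pucci operators with the ellipticity constants of $F$. We use the following known facts.
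\begin{itemize}
\item[(i)] Bounded subsets of $\mathcal S$ are locally equicontinuous. The class $\mathcal S$ is closed under locally uniform limits and obeys the strong maximum and minimum principles. Viscosity solutions are stable under locally uniform convergence of the solutions and of the operators \cite[Chapters 2 and 4]{CC}.
\item[(ii)] A solution of (\ref{eq}) is $C^1$, and it belongs to $\mathcal S$ together with its first derivatives \cite[Chapter 5]{CC}.
\item[(iii)] If $w\in\mathcal S$, then for almost every $x_0$ there is an affine function $l$ with $w(x)-l(x)=O(|x-x_0|^2)$ \cite[Chapter 7]{CC}.
\item[(iv)] Let $B$ be a ball and $x_0\in\partial B$. Suppose that, near $x_0$, $w$ is continuous, belongs to $\mathcal S$ outside $\overline B$ and vanishes on $\partial B$. Then $w(x)=G\cdot(x-x_0)+o(|x-x_0|)$ for $x\notin B$, with some $G\in\R^n$. This is Krylov's boundary estimate; see \cite[Theorem 1.1]{SS}.
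\end{itemize}

The next lemma is Savin's theorem \cite{Sa}. We recall the compactness proof (cf. \cite{ASS}), to make clear that $C^1$ regularity of $F$ near $0$ is enough.

\begin{Lemma}\label{flat}
There are $\varepsilon_0,C>0$ such that every solution of (\ref{eq}) in $B_2$ with $\sup|u|\leq\varepsilon_0$ satisfies $\|u\|_{C^{2,1/2}(B_1)}\leq C\sup_{B_2}|u|$.
\end{Lemma}

\begin{proof}
Choose $r\in(0,1/2)$ and $C_1$ so that every harmonic function $w$ in $B_1$ with $|w|\leq1$ has a second order Taylor polynomial $P_w$ with $\|P_w\|_{C^2(B_1)}\leq C_1-1$ and $|w-P_w|\leq\frac12r^{5/2}$ in $B_r$. We claim that there is $\varepsilon_1>0$ with the following property. If
$$
|M_0|\leq\varepsilon_1,\quad F(M_0)=0,\quad F(M_0+D^2v)=0\ \text{ in }B_1,\quad|v|\leq\varepsilon\leq\varepsilon_1,
$$
then there is a quadratic polynomial $P$ with $\|P\|_{C^2(B_1)}\leq C_1\varepsilon$, $F(M_0+D^2P)=0$ and $|v-P|\leq r^{5/2}\varepsilon$ in $B_r$.

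Otherwise there are counterexamples $M_k,v_k,\varepsilon_k$ with $M_k\to0$ and $\varepsilon_k\to0$. The operators $\varepsilon_k^{-1}F(M_k+\varepsilon_kM)$ converge locally uniformly to $\tr M$. By (i), a subsequence of $v_k/\varepsilon_k$ converges locally uniformly to a harmonic function $w$. By ellipticity there are $c_k\to0$ such that $P_k=\varepsilon_k(P_w+c_k|x|^2)$ satisfies $F(M_k+D^2P_k)=0$. For large $k$ this polynomial has all the required properties, which is a contradiction.

We apply the claim around any point of $B_1$, starting with $M_0=0$ and $\varepsilon=\sup|u|$. We then iterate, replacing $v$, $M_0$, $\varepsilon$ by $r^{-2}(v-P)(rx)$, $M_0+D^2P$, $r^{1/2}\varepsilon$. All the matrices produced have norm at most $C_1\varepsilon_0/(1-r^{1/2})$, which is less than $\varepsilon_1$ if $\varepsilon_0$ is small. Summing the rescaled polynomials we get, at every $x_0\in B_1$, a quadratic approximation of $u$ with coefficients bounded by $C\sup|u|$ and with error at most $C\sup|u|\,|x-x_0|^{5/2}$. This is equivalent to the assertion.
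\end{proof}

\begin{Lemma}\label{inf}
Let $u$ solve (\ref{eq}) near $0$, with $u(x)=o(|x|^2)$. If the set $\{u=0\}$ has positive lower density at $0$, then $u$ vanishes to infinite order at $0$.
\end{Lemma}

\begin{proof}
Let $m(r)=\sup_{B_r}|u|$. If the conclusion fails, then $m>0$ and there are $r_k\to0$ such that $m(2r_k)/m(r_k)$ is bounded. The functions $u_k(x)=u(r_kx)/m(r_k)$ solve $\varepsilon_k^{-1}F(\varepsilon_kD^2u_k)=0$, where $\varepsilon_k=m(r_k)/r_k^2\to0$. By (i), a subsequence converges locally uniformly in $B_2$ to a harmonic function $w$ with $\sup_{B_1}|w|=1$. But $w$ vanishes on $B_1\cap\limsup_k\{u_k=0\}$, a set of positive measure. This is impossible.
\end{proof}

\vskip0.2cm\noindent{\it e) end of the proof of Theorem 1}\vskip0.2cm

\noindent Let $\Omega_0$ be the interior of $\{u=0\}$. Suppose that $u$ vanishes to infinite order at $x_0$. Lemma \ref{flat}, applied to $r^{-2}u(x_0+rx)$ for small $r$, shows that $u$ is $C^{2,1/2}$ near $x_0$ and that $\nabla u$ and $D^2u$ also vanish to infinite order there. The equation and (\ref{hyp}) give (\ref{ineq}). By Theorem \ref{t2}, $x_0\in\Omega_0$.

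Suppose instead that $\{u=0\}$ has positive measure. Take a density point $x_0$ of this set at which (iii) holds. The affine function in (iii) is then zero. So the functions $r^{-2}u(x_0+rx)$ are locally bounded as $r\to0$, and by (i) they are locally equicontinuous. They tend to zero in measure on bounded sets, hence locally uniformly. By Lemma \ref{inf}, $u$ vanishes to infinite order at $x_0$. In both cases, therefore, $\Omega_0\neq\emptyset$.

If $\Omega_0\neq\Omega$, there are a ball $B\subseteq\Omega_0$ and a point $x_1\in\partial B\cap(\Omega\setminus\Omega_0)$. We now argue as in \cite{AS}. Let $w$ be a first derivative of $u$, and let $e$ be the outer normal to $B$ at $x_1$. By (ii) we can apply (iv), and $G=ae$ for some $a\in\R$ because $w=0$ on $\partial B$. Since $w=0$ in $B$, the functions $r^{-1}w(x_1+rx)$ converge locally uniformly to $a(x\cdot e)_+$. This limit belongs to $\mathcal S$, so $a=0$ by the strong maximum or minimum principle. It follows that $u(x)=o(|x-x_1|^2)$. By Lemma \ref{inf}, $u$ vanishes to infinite order at $x_1$. Then $x_1\in\Omega_0$, a contradiction. Theorem \ref{t1} is proved.

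\section{Proof of Theorem 3}

The solution will depend only on the first three coordinates, which we now call $x,y,z$. We work in the region $|y|,|z|\leq2$. We fix a large integer $j_0$; the constants below depend neither on $j_0$ nor on the index $j$.

\vskip0.2cm\noindent{\it a) the solution}\vskip0.2cm

\noindent Let $\chi\in C^\infty(\R)$ be nondecreasing, with $\chi(\tau)=0$ for $\tau\leq0.4$ and $\chi(\tau)=1$ for $\tau\geq0.6$. For $j\geq j_0-1$ we set
$$
k_j=j^3,\qquad\eta_j=k_j^{-5},\qquad\ell_j=\frac{50\log j}{j^2},\qquad x_j=-\sum_{i\geq j}\ell_i,
$$
and $x_j(\tau)=x_j+\tau\ell_j$, $I_j=[x_j,x_{j+1}]$, $\chi_j(x)=\chi((x-x_j)/\ell_j)$. Let $d_j=(k_{j+1}/k_{j-1})^2$, and consider the functions of $x$
$$
\beta_j=(1-\chi_j)k_j+\chi_jk_{j+2},\qquad a_j=\beta_j^2/k_j^2,\qquad b_j=(1-\chi_j)d_j+\chi_j .
$$
The functions $\beta_j/k_j-1$, $a_j-1$, $b_j-1$ have derivatives of order $i\geq0$ bounded by $C_ij^{-1}\ell_j^{-i}$. Note also that $k_j\ell_j=50j\log j$. We define $v_j=e^{-\varphi_j}$ by
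$$
\varphi_j'=\beta_j,\qquad\varphi_{j}(x_{j+1})=\varphi_{j+1}(x_{j+1}),\qquad\varphi_{j_0}(x_{j_0})=j_0^2\log j_0 .
$$

For even $j$ we put
$$
q_j(x,z)=\frac{z^2}2-z\int_{x_j}^xa_j+\int_{x_j}^x\frac{b_j}{2\beta_j},
$$
\begin{equation}\label{U}
U_j=\re\Big[v_j(x)e^{ik_jy}\big(1+\eta_j(-\beta_jyz+ik_jq_j)\big)\Big],\qquad L_j(M)=\tr M+(d_j-1)M_{33}.
\end{equation}
For odd $j$ we use the same formulas with $y$ and $z$ interchanged, so that $M_{33}$ becomes $M_{22}$. Whenever $j$ is fixed we shall write out only the even case. The solution is
\begin{equation}\label{u}
u=(1-\chi_j)U_{j-1}+U_j+\chi_jU_{j+1}\ \text{ for }x\in I_j,\ j\geq j_0,\qquad u=0\ \text{ for }x\geq0 .
\end{equation}

On an interval where $\chi_j$ is constant we have, omitting the index $j$,
$$
(\partial_x^2+a\partial_y^2+b\partial_z^2)(ve^{iky}P)=ve^{iky}\big(-2\beta P_x+2iakP_y+P_{xx}+aP_{yy}+bP_{zz}\big).
$$
The expression in parentheses vanishes for $P=1$. For $P=-\beta yz+ikq$ it equals $(2i\beta kaz-ikb)-2iak\beta z+ikb=0$. Hence $L_j(D^2U_j)=0$ for $x\leq x_j(0.4)$, and $L_{j+1}(D^2U_j)=0$ for $x\geq x_j(0.6)$. Between $x_{j-1}(0.6)$ and $x_j(0.4)$ we have $u=U_{j-1}+U_j$. So, for $j>j_0$, $u$ is smooth across $x=x_j$ and
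\begin{equation}\label{lin}
L_j(D^2u)=0\qquad\text{for }x_{j-1}(0.6)\leq x\leq x_j(0.4).
\end{equation}

Next we compare the amplitudes on $I_j$. The functions $\varphi_{j-1}-\varphi_j$ and $\varphi_{j+1}-\varphi_j$ vanish at $x_j$ and at $x_{j+1}$ respectively, and both have derivative $k_{j+1}-\beta_j$ on $I_j$. This derivative is nonincreasing. It equals $(3+o(1))j^2$ for $x\leq x_j(0.4)$ and $-(3+o(1))j^2$ for $x\geq x_j(0.6)$. Since $e^{-j^2\ell_j/2}=j^{-25}$, we obtain
\begin{equation}\label{dom}
\begin{array}{ll}
v_{j-1}\leq v_j\ \text{ on }[x_j,x_j(0.6)],&\quad v_{j-1}\leq j^{-25}v_j\ \text{ on }[x_j(0.2),x_j(0.6)],\\[0.1cm]
v_{j+1}\leq v_j\ \text{ on }[x_j(0.4),x_{j+1}],&\quad v_{j+1}\leq j^{-25}v_j\ \text{ on }[x_j(0.4),x_j(0.8)].
\end{array}
\end{equation}
In particular $|D^iu|\leq C_ik_j^iv_j$ for $x\in I_j$ and all $i\geq0$.

Let $H$ be the continuous increasing function on $[x_{j_0},0)$ which equals $\varphi_j$ on $I_j$. Its increment on $I_j$ is comparable to $j\log j$, so
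\begin{equation}\label{H}
C^{-1}j^2\log j\leq H\leq Cj^2\log j\qquad\text{on }I_j .
\end{equation}
Thus all derivatives of $u$ tend to zero as $x\to0^-$, and $u$ is $C^\infty$ for $x>x_{j_0}$.

Finally we bound the Hessian from below. The terms of (\ref{u}) which contain a factor $\eta_{j-1}$, $\eta_j$ or $\eta_{j+1}$ have second derivatives bounded by $C\eta_jk_j^3v_j$. Among the other terms only $v_j\cos k_jy$ depends on $y$. Hence $u_{yy}^2+u_{xy}^2\geq k_j^4v_j^2/4$, and
\begin{equation}\label{size}
\tfrac12k_j^2e^{-H(x)}\leq|D^2u|\leq Ck_j^2e^{-H(x)}\qquad\text{for }x\in I_j .
\end{equation}

\vskip0.2cm\noindent{\it b) the equation in the middle of a layer}\vskip0.2cm

\noindent In the middle of $I_j$ the decay rate of $U_j$ increases, $U_{j-1}$ disappears and $U_{j+1}$ is created. The following lemma shows that $u$ solves an autonomous equation there too.

\begin{Lemma}\label{mid}
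For $j\geq j_0$ there is $g_j\in C^\infty(\mathbb S^n\setminus\{0\})$ with
\begin{equation}\label{g}
|g_j(M)|\leq\frac Cj|M|,\qquad|Dg_j(M)|\leq\frac Cj,\qquad|D^2g_j(M)|\leq\frac{Cj^{30}}{|M|},
\end{equation}
such that $\Delta u=g_j(D^2u)$ for $x_j(0.25)\leq x\leq x_j(0.75)$ and $|y|,|z|\leq1$.
\end{Lemma}

\begin{proof}
We omit the index $j$ and write $\delta=1/j$. Let
$$
X=x+\eta yz,\qquad Y=y+\eta q(x,z),\qquad\psi=-\varphi(X)+ikY .
$$
The function $U_j$ is the first order Taylor polynomial of $\re e^\psi$ with respect to the parameter $\eta$. As $\eta k\leq1$, Taylor's formula and (\ref{dom}) show that $R=u-\re e^\psi$ satisfies
\begin{equation}\label{R}
|D^iR|\leq C(\eta^2k^2+j^{-25})k^i|e^\psi|\leq Cj^{-24}k^i|e^\psi|,\qquad0\leq i\leq4,
\end{equation}
for $x_j(0.2)\leq x\leq x_j(0.8)$. Since $R$ is real, we can write
\begin{equation}\label{Q}
D^2u=k^2\re(e^\psi Q),\qquad Q=k^{-2}\big(\nabla\psi\otimes\nabla\psi+D^2\psi+e^{-\psi}D^2R\big).
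\end{equation}

We regard $Q$ as a function of $(s,y,z)$, where $s=\varphi(X)$, in the region $x_j(0.22)\leq X\leq x_j(0.78)$, $|y|,|z|\leq2$. In the rest of this proof $O(\epsilon)$ denotes a smooth function which is bounded by $C\epsilon$ \emph{together with its derivatives of order at most two}. The derivatives are taken with respect to $s,y,z$, and to the angle $\vartheta$ introduced below. On a function of $x=X-\eta yz$ the operators $\partial_s$, $\partial_y$, $\partial_z$ act as $\beta(X)^{-1}\partial_x$, $-\eta z\partial_x$, $-\eta y\partial_x$. From this and from $\ell\leq\delta$ we get
$$
\beta(X)/k=1+O(\delta),\qquad\beta'(X)/k^2=O(\delta),
$$
$$
q_x=-z+O(\delta),\qquad q_z=z+O(\delta),\qquad k^{-1}D^2q=O(\delta).
$$
Put $w=-y+iz$ and
$$
\zeta=(-\beta(X)/k,\,i,\,0),\qquad\zeta_0=(-1,i,0),\qquad\xi=(-iz,\,-z,\,w).
$$
If $n>3$, vectors and matrices are completed with zeros. Since $\nabla X=(1,\eta z,\eta y)$ and $\nabla Y=(\eta q_x,1,\eta q_z)$, we find
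$$
k^{-1}\nabla\psi=\zeta+\eta\xi+O(\eta\delta),\qquad k^{-2}D^2\psi=-k^{-2}\beta'(X)\,\mathbf e_1\otimes\mathbf e_1+O(\eta\delta).
$$
By (\ref{R}), $k^{-2}e^{-\psi}D^2R=O(k^2j^{-24})=O(j^{-18})$, while $\eta\delta=j^{-16}$. Therefore
\begin{equation}\label{exp}
Q=Q_0(s)+\eta(\zeta_0\otimes\xi+\xi\otimes\zeta_0)+O(\eta\delta),
\end{equation}
where $Q_0=\zeta\otimes\zeta-k^{-2}\beta'(X)\,\mathbf e_1\otimes\mathbf e_1$. The matrix $Q_0$ depends only on $s$, its third row and column vanish, and $Q_0=\zeta_0\otimes\zeta_0+O(\delta)$. We also note that
\begin{equation}\label{null}
\zeta_0\cdot\zeta_0=\zeta_0\cdot\xi=0 .
\end{equation}

We now treat the phase as an independent variable. For $p=-s+i\vartheta\in\C/2\pi i\Z$ let
$$
\mathcal M(p,w)=k^2\re\big(e^pQ(s,y,z)\big).
$$
By (\ref{Q}), $D^2u=\mathcal M(\psi,w)$. For $M\in\mathbb S^n$ we set
$$
m(M)=-M_{22}+iM_{12},\qquad\tilde m(M)=-M_{13}-iM_{23}.
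$$
From (\ref{exp}) and (\ref{null}) we obtain
\begin{align*}
m(\mathcal M)&=k^2e^p\big(1+O(\delta)+O(\eta)\big),\\
\tilde m(\mathcal M)&=\eta k^2e^p\big(w+O(\delta)\big),\\
\tr\mathcal M&=k^2e^{-s}\big(O(\delta)+O(\eta\delta)\big).
\end{align*}
In the first and the third line the terms $O(\delta)$ come from $Q_0$, and so do not depend on $w$. On the set $\{m\neq0\}$ consider the functions
$$
Z(M)=\log\frac{m(M)}{k^2}\in\C/2\pi i\Z,\qquad W(M)=\frac{\tilde m(M)}{\eta\,m(M)}\in\C .
$$
The preceding formulas become
\begin{equation}\label{ZW}
\begin{gathered}
Z(\mathcal M)=p+E_0(p)+E_1(p,w),\qquad W(\mathcal M)=w+E_2(p,w),\\
\tr\mathcal M=|m(\mathcal M)|\big(f_0(p)+f_1(p,w)\big),
\end{gathered}
\end{equation}
with $E_0,E_2,f_0=O(\delta)$, $E_1=O(\eta)$ and $f_1=O(\eta\delta)$.

We multiply these five functions by a cutoff in $s$, with bounded derivatives, which equals $1$ for $x_j(0.24)\leq X\leq x_j(0.76)$. We multiply $E_1$, $E_2$, $f_1$ also by a fixed cutoff in $w$ which equals $1$ for $|y|,|z|\leq1$. In this way they are extended to $(\C/2\pi i\Z)\times\C$ with the same bounds, and $E_0$, $f_0$ are still independent of $w$. For large $j_0$ the map
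$$
\Theta(p,w)=(p+E_0+E_1,\ w+E_2)
$$
is uniformly $C^1$--close to the identity. By the contraction principle it is a diffeomorphism of $(\C/2\pi i\Z)\times\C$, and its inverse $(Z,W)\mapsto(p,w)$ has bounded first and second derivatives. Differentiating the identity $p+E_0(p)+E_1(p,w)=Z$ with respect to the two real components of $W$, we get $|D_Wp|\leq C\eta$. Hence $f=(f_0+f_1)\circ\Theta^{-1}$ satisfies
\begin{equation}\label{f}
\|f\|_{C^2}\leq C\delta,\qquad|D_Wf|\leq C\eta\delta .
\end{equation}

Let $\sigma\in C^\infty(\R)$ vanish on $(-\infty,1/4]$ and equal $1$ on $[1/2,\infty)$. We define
$$
g_j(M)=\sigma\Big(\frac{|m(M)|}{|M|}\Big)\,|m(M)|\,f\big(Z(M),W(M)\big),
$$
with $g_j=0$ where $m(M)=0$. On the support of the first factor we have $|D^iZ|\leq C|M|^{-i}$ and $|D^iW|\leq C\eta^{-1}|M|^{-i}$ for $i=1,2$. In $Dg_j$ the factor $\eta^{-1}$ is compensated by the second bound in (\ref{f}). In $D^2g_j$ we lose at most $\eta^{-2}=j^{30}$. This proves (\ref{g}).

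At the points in the statement the cutoffs in $s$ and $w$ equal $1$. The same is true of $\sigma$, because $|m(\mathcal M)|/|\mathcal M|=2^{-1/2}+O(\delta)$ by (\ref{exp}). So (\ref{ZW}) gives $g_j(D^2u)=\tr D^2u$.
\end{proof}

\vskip0.2cm\noindent{\it c) the operator}\vskip0.2cm

\noindent It remains to join the equations found so far. This is possible because, by (\ref{size}), different layers produce Hessians of different sizes.

Let $T(M)=\log(1/|M|)$ and $H_j(\tau)=H(x_j(\tau))$. Choose smooth functions $A_j$ ($j\geq j_0$) and $K_j$ ($j>j_0$) from $\R$ to $[0,1]$, with uniformly bounded first and second derivatives, such that
$$
\supp A_j\subseteq[H_j(0.3),H_j(0.7)],\qquad\supp K_j\subseteq[H_{j-1}(0.65),H_j(0.35)],
$$
and $\sum A_j+\sum K_j=1$ on $[H_{j_0}(0.4),\infty)$. Such functions exist since consecutive intervals overlap on a length greater than $1$. We set $F(0)=0$ and, for $M\neq0$,
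$$
F(M)=\tr M-\sum_{j\geq j_0}A_j(T(M))\,g_j(M)+\sum_{j>j_0}K_j(T(M))\big(L_j(M)-\tr M\big).
$$
The sums are locally finite, so $F$ is smooth outside the origin.

We first verify the equation in the set $\{x>x_{j_0}(0.5),\ |y|<1,\ |z|<1\}$. It is trivial for $x\geq0$. If $x\in I_i$, then (\ref{size}) gives $|T(D^2u)-H(x)|\leq7\log i$. On the other hand $H$ varies by at least $\frac14i\log i$ between $x$ and $x\pm\ell_i/100$. Hence
$$
H(x-\ell_i/100)\leq T(D^2u)\leq H(x+\ell_i/100).
$$
In particular $T(D^2u)\geq H_{j_0}(0.4)$, so that
$$
F(D^2u)=\sum_jA_j(T(D^2u))\big(\Delta u-g_j(D^2u)\big)+\sum_jK_j(T(D^2u))\,L_j(D^2u).
$$
Recall that $\ell_{i+1}/\ell_i\to1$. If $A_j(T(D^2u))\neq0$, then $x_j(0.25)\leq x\leq x_j(0.75)$ and Lemma \ref{mid} applies. If $K_j(T(D^2u))\neq0$, then $x_{j-1}(0.6)\leq x\leq x_j(0.4)$ and (\ref{lin}) applies. Thus every term vanishes, and $F(D^2u)=0$.

We turn to the regularity of $F$. If $T(M)\leq H(x_{j_0})$, then $F(M)=\tr M$. If $T(M)\in H(I_j)$, then (\ref{g}) and the bound $|d_j-1|\leq C/j$ give
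$$
|F(M)-\tr M|\leq\frac Cj|M|,\qquad|DF(M)-I|\leq\frac Cj,\qquad|D^2F(M)|\leq\frac{Cj^{30}}{|M|}.
$$
So $F\in C^1(\mathbb S^n)$, $DF(0)=I$, and $|DF-I|\leq C/j_0\leq\varepsilon$ if $j_0$ is large. Let $\mu_*(r)=(\log|\log r|/|\log r|)^{1/2}$, a function which is increasing near $0$. By (\ref{H}), $T(M)$ is comparable to $j^2\log j$. Hence $|DF(M)-I|\leq C\mu_*(|M|)$ for small $M\neq0$, and $|D^2F(M)|\leq C|M|^{-2}$ for all $M\neq0$.

Suppose now that $|M-N|\leq r$ with $r$ small. If $|M|\leq r^{1/4}$, then
$$
|DF(M)-DF(N)|\leq C\mu_*(2r^{1/4})\leq C\mu_*(r).
$$
If $|M|>r^{1/4}$, the bound for $D^2F$ gives $|DF(M)-DF(N)|\leq Cr^{1/2}\leq C\mu_*(r)$. This proves (\ref{mod}).

By (\ref{size}), $D^2u\neq0$ for $x<0$, so the support of $u$ is $\{x\leq0\}$. The equation holds in some ball $B_{r_0}$, and we replace $u$ by $r_0^{-2}u(r_0\,\cdot)$. Theorem \ref{t3} is proved.

\begin{Rem}\label{last}
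In step a) take instead $\eta_j=0$, $\ell_j=j^{-2}$ and $\varphi_{j_0}(x_{j_0})=j_0^2$. Then $v_{j-1}$, $v_j$, $v_{j+1}$ are comparable on $I_j$, and $H$ is comparable to $j^2$ there. The function $u$ is still smooth and satisfies (\ref{size}). Since now $k_j\ell_j=j$, direct differentiation of (\ref{u}) gives $|\Delta u|\leq Cj^{-1}k_j^2v_j$ on $I_j$. Thus $u$ satisfies (\ref{ineq}) with $\mu(r)=|\log r|^{-1/2}$ near $0$, and Theorem \ref{t2} fails for this modulus.
\end{Rem}

\begin{thebibliography}{99}

\bibitem{AS} S. N. Armstrong, L. Silvestre, Unique continuation for fully nonlinear elliptic equations, Math. Res. Lett. 18 (2011), 921--926.

\bibitem{ASS} S. N. Armstrong, L. Silvestre, C. K. Smart, Partial regularity of solutions of fully nonlinear, uniformly elliptic equations, Comm. Pure Appl. Math. 65 (2012), 1169--1184.

\bibitem{Ba} A. Banerjee, A note on the unique continuation property for fully nonlinear elliptic equations, Commun. Pure Appl. Anal. 14 (2015), 623--626.

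\bibitem{BN} L. Bers, L. Nirenberg, On a representation theorem for linear elliptic systems with discontinuous coefficients and its applications, in: Convegno Internazionale sulle Equazioni Lineari alle Derivate Parziali (Trieste, 1954), Cremonese, Roma, 1955, 111--140.

\bibitem{CC} L. A. Caffarelli, X. Cabr\'e, Fully Nonlinear Elliptic Equations, Amer. Math. Soc. Colloq. Publ. 43, Providence, 1995.

\bibitem{DP} D. Del Santo, M. Prizzi, Backward uniqueness for parabolic operators with non--Lipschitz coefficients, arXiv:math/0402138.

\bibitem{FSV} L. Ferreri, L. Spolaor, B. Velichkov, Unique continuation for nonlinear variational problems, preprint, 2024.

\bibitem{Ho} L. H\"ormander, Uniqueness theorems for second order elliptic differential equations, Comm. Partial Differential Equations 8 (1983), 21--64.

\bibitem{Je} C. Jeznach, Elliptic unique continuation below the Lipschitz threshold, arXiv:2507.23614.

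\bibitem{KT} H. Koch, D. Tataru, Carleman estimates and unique continuation for second-order elliptic equations with nonsmooth coefficients, Comm. Pure Appl. Math. 54 (2001), 339--360.

\bibitem{Li} M. Liu, Boundary measurements and unique continuation for scalar H\"older conductivities, arXiv:2612.10207.

\bibitem{Ma} N. Mandache, On a counterexample concerning unique continuation for elliptic equations in divergence form, Math. Phys. Anal. Geom. 1 (1998), 273--292.

\bibitem{Mi} K. Miller, Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients, Arch. Rational Mech. Anal. 54 (1974), 105--117.

\bibitem{NV} N. Nadirashvili, S. Vl\u adu\c t, Nonclassical solutions of fully nonlinear elliptic equations, Geom. Funct. Anal. 17 (2007), 1283--1296.

\bibitem{Pl} A. Pli\'s, On non-uniqueness in Cauchy problem for an elliptic second order differential equation, Bull. Acad. Polon. Sci. 11 (1963), 95--100.

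\bibitem{Sa} O. Savin, Small perturbation solutions for elliptic equations, Comm. Partial Differential Equations 32 (2007), 557--578.

\bibitem{SS} L. Silvestre, B. Sirakov, Boundary regularity for viscosity solutions of fully nonlinear elliptic equations, Comm. Partial Differential Equations 39 (2014), 1694--1717.

\bibitem{Ta} S. Tarama, Local uniqueness in the Cauchy problem for second order elliptic equations with non-Lipschitzian coefficients, Publ. Res. Inst. Math. Sci. 33 (1997), 167--188.

\bibitem{Par} Space-like strong unique continuation for fully nonlinear parabolic equations, preprint, arXiv:2612.08587.

\end{thebibliography}

\end{document}
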